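\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ceq}{\coloneqq}
\newcommand{\DS}{\mathrm{DS}}
\newcommand{\Cost}{\mathcal{C}}
\newcommand{\nd}{\delta_{\square}}
\newcommand{\ndOT}{\delta^{\mathsf{OT}}_{\square}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ext}{ext}

\title{The Integrality Gap of the Cut Distance\\ Is Bounded and Exceeds Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The cut distance between two graphs of the same order comes in two versions. The distance $\nd$ minimises over bijections between the vertex sets. The distance $\ndOT$, on which the theory of graph limits is built, minimises over fractional alignments. Lov\'asz conjectured that $\nd\le2\ndOT$. Recently, Breitung, Gervens and Grohe proved that $\nd=O(t\log(1/t)\log\log(1/t))$ for small $t=\ndOT$, and found graphs for which the ratio is exactly $2$.

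We show that the conjecture is true up to the value of the constant and false as stated. First, $\nd\le C\cdot\ndOT$ for an absolute constant $C$, even for graphs with arbitrary real edge weights. Second, there are simple graphs with $\nd>2.088\cdot\ndOT$.
\end{abstract}

\section{Introduction}

Cut distance measures how well two graphs can be superimposed so that every pair of vertex sets spans about the same number of edges in both. For graphs $G,H$ of order $n$ with adjacency matrices $A,B$, it is given by
\[
  \nd(G,H)\ceq\frac1{n^2}\min_P\norm{A-PBP^\top}_\square .
\]
Here $P$ ranges over permutation matrices, and the cut norm $\norm{\cdot}_\square$ is the largest absolute value of the sum of a submatrix.

\subparagraph*{Fractional Alignments.}
In the theory of graph limits \cite{BCLSV,Lov}, a vertex of $G$ may be divided among several vertices of $H$, so that a doubly stochastic matrix takes the place of $P$. Following Breitung, Gervens and Grohe \cite{BGG}, we denote the resulting optimal transport distance by $\ndOT$; the definition is recalled in Section~\ref{sec:prelim}. It equals the limit of $\nd$ along larger and larger blowups of the two graphs \cite{Lov}.

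\subparagraph*{The Integrality Gap.}
Trivially, $\ndOT\le\nd$. Lov\'asz \cite[Conjecture~9.28]{Lov} conjectured that $\nd\le2\ndOT$ for all simple graphs of the same order. Borgs, Chayes, Lov\'asz, S\'os and Vesztergombi \cite[Theorem~2.3]{BCLSV} had shown that $\nd\le32(\ndOT)^{1/67}$. The strongest bound so far is
\begin{equation}\label{eq:BGG}
  \nd\le C\,\ndOT\,\ln\frac{e}{\ndOT}\,\ln\Bigl(e\ln\frac{e}{\ndOT}\Bigr),
\end{equation}
proved in \cite{BGG}. We remove both logarithmic factors, which gives the optimal order of growth.

\begin{theorem}[Upper Bound]\label{thm:upper}
For all graphs $G,H$ of the same order,
\[
  \nd(G,H)\le 6\cdot10^6\cdot\ndOT(G,H).
\]
The same holds with arbitrary real symmetric matrices in place of the adjacency matrices.
\end{theorem}

The largest ratio known so far was exactly $2$, attained by a pair of graphs in \cite{BGG}. We show that it can be exceeded, and thus disprove Lov\'asz's conjecture.

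\begin{theorem}[Lower Bound]\label{thm:lower}
For every $c<\frac12\bigl(1+\sqrt{5+16/\pi}\,\bigr)=2.088\ldots$, there are simple graphs $G,H$ of the same order with
\[
  \nd(G,H)>c\cdot\ndOT(G,H).
\]
\end{theorem}

\noindent Theorem~\ref{thm:upper} follows from Theorem~\ref{thm:rounding}, and Theorem~\ref{thm:lower} follows from Propositions~\ref{prop:system} and~\ref{prop:graphs}. We do not determine the optimal constant, and we have not tried to optimise the one in Theorem~\ref{thm:upper}.

\subsection{Related Work}
The proof of \eqref{eq:BGG} relies on thin matchings, a notion due to Anari, Charikar and Ramakrishnan \cite{ACR}. Haqi and Oveis Gharan \cite{HO} round any fractional perfect matching to a perfect matching, possibly outside its support, while increasing each cut by a factor of at most $O(\log n\log\log n)$. They ask whether the dependence on $n$ can be removed. We do not answer this question. Instead, we obtain a constant factor for a weaker requirement, which is enough for the cut distance. For spanning trees, the corresponding question was recently settled in \cite{OAI}, building on Anari and Oveis Gharan \cite{AO}. Like these works, we use effective resistances and the theorem of Marcus, Spielman and Srivastava \cite{MSS}, but we do not use the existence of thin trees.

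Sparsification by repeated application of \cite{MSS} is a known technique; see \cite{HarO,FY,PZ}. From \cite{BGG} we borrow three ideas: bounding the cut norm through a transport inequality for the matching, restricting bijections by marker vertices, and aligning two graphs by averaging the two perfect matchings of a cycle.

\section{Preliminaries}\label{sec:prelim}

We write $(x)_+\ceq\max\{x,0\}$, and $\one_S$ is the indicator vector of a set $S$. The graphs $G,H$ have disjoint vertex sets $V,W$ of size $n$ and adjacency matrices $A,B$. The set of doubly stochastic matrices in $\R^{V\times W}$ is $\DS(V,W)$. For $Q\in\DS(V,W)$ and $F,F'\colon V\times W\to\R$, let
\[
  D_Q(F,F')\ceq\sum_{(v,w),\,(v',w')}Q_{vw}Q_{v'w'}\,(A_{vv'}-B_{ww'})\,F(v,w)F'(v',w').
\]
We call $A_{vv'}-B_{ww'}$ the \emph{discrepancy} of the pairs $(v,w)$ and $(v',w')$. The \emph{cost} $\Cost(Q)$ is the maximum of $|D_Q(F,F')|$ over $\{0,1\}$-valued $F,F'$. By bilinearity,
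\begin{equation}\label{eq:four}
  |D_Q(F,F')|\le4\,\Cost(Q)\qquad\text{for all $[-1,1]$-valued }F,F'.
\end{equation}
The cost $\Cost(\sigma)$ of a bijection $\sigma\colon V\to W$ is that of its permutation matrix. Then
\[
  \ndOT(G,H)=n^{-2}\min_Q\Cost(Q)\qquad\text{and}\qquad\nd(G,H)=n^{-2}\min_\sigma\Cost(\sigma).
\]

The \emph{components} of $Q$ are the connected components of $\supp(Q)$, viewed as a bipartite graph on $V\cup W$. A bijection is \emph{compliant} with $Q$ if it maps every vertex into its own component. For $S\subseteq V\cup W$ and $X\subseteq V$, with $Q$ understood, we write
\[
  F[S]\ceq\sum_{v,w}Q_{vw}F(v,w)\bigl(\one_S(v)-\one_S(w)\bigr)
  \qquad\text{and}\qquad
  X_\sigma[S]\ceq|X\cap S|-|\sigma(X)\cap S|.
\]
Both expressions are additive in $S$. The first vanishes if $S$ is a component, and so does the second if $\sigma$ is compliant.

\section{The Integrality Gap of the Cut Distance}

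In this section, we reduce the two theorems to three statements that no longer involve a given pair of graphs. These are proved in Appendices~\ref{app:lower} and~\ref{app:upper}.

\subsection{The Lower Bound}

A \emph{test system} consists of a matrix $Q_0\in\DS(V_0,W_0)$ and a random subset $S$ of $V_0\cup W_0$ whose distribution has rational probabilities. We associate two numbers with it:
\[
  I\ceq\min_{\sigma}\max_{X\subseteq V_0}\E\bigl|X_\sigma[S]\bigr|
  \qquad\text{and}\qquad
  \Phi\ceq\max_{F}\E\bigl(F[S]^2\bigr),
\]
where $\sigma$ ranges over compliant bijections and $F$ over $\{0,1\}$-valued functions on $V_0\times W_0$.

\begin{proposition}\label{prop:system}
For every $0<J<1+4/\pi$, there are test systems with $I^2\ge J\Phi$ and arbitrarily large $I$.
\end{proposition}

\noindent\emph{Proof Idea.}
The random set is one of two types. A fractional alignment faces a trade-off: the sum of its suitably normalised responses to the two types is at most $1+o(1)$. A bijection has no such trade-off. It always admits a set $X$ that responds to both types at once, and the two responses account for the summands $4/\pi$ and $1$.

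\begin{proposition}\label{prop:graphs}
For every test system, every integer $N\ge2$ and every
\[
  c<\frac{NI+N(N-1)}{N^2+\Phi/4},
\]
there are simple graphs $G,H$ of the same order with $\nd(G,H)>c\cdot\ndOT(G,H)$.
\end{proposition}

\noindent\emph{Proof Idea.}
We attach a gadget to each possible set $S$. Under a fractional alignment, a cut can collect $z\cdot F[S]$ from the gadget, for some $z\in[-N,N]$, but then it collects at most $N^2-z^2$ from a family of marker vertices. Under a bijection, a parity argument gives a cut that has $|z|=N$ and still collects $N(N-1)$ from the markers.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The constant in the theorem is the positive root of $\rho(\rho-1)=1+4/\pi$. So we can choose $\rho>\max\{c,1\}$ with $J\ceq\rho(\rho-1)<1+4/\pi$. Take the test systems of Proposition~\ref{prop:system}, and let $N\ceq\lceil I/(2\rho-2)\rceil$. As $I\to\infty$,
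\[
  \frac{NI+N(N-1)}{N^2+\Phi/4}\ge\frac{NI+N(N-1)}{N^2+I^2/(4J)}
  \longrightarrow\frac{2\rho-1}{1+(\rho-1)/\rho}=\rho .
\]
Now apply Proposition~\ref{prop:graphs}.
\end{proof}

\subsection{The Upper Bound}

For $Q\in\DS(V,W)$ and $x\in\R^{V\cup W}$, let $\norm x_Q\ceq\sum_{v,w}Q_{vw}|x_v-x_w|$. A thin matching $P$ bounds $\norm x_P$ in terms of $\norm x_Q$ for every single $x$. We only compare the maxima of the two quantities over a linear image of a cube, and we let $P$ depend on this image.

\begin{theorem}[Rounding]\label{thm:rounding}
Let $C_0\ceq6.4\cdot10^5$. For every $Q\in\DS(V,W)$ and every linear map $M\colon\R^m\to\R^{V\cup W}$, there is a permutation matrix $P\in\DS(V,W)$ with
\[
  \max_{\norm y_\infty\le1}\norm{My}_P\le C_0\max_{\norm y_\infty\le1}\norm{My}_Q .
\]
\end{theorem}

\paragraph*{Proof Overview.}
We regard $Q$ as a flow from $V$ to $W$. First, we reroute it so that it splits into pieces in which all cuts have weight at least one. The total loss is a factor of $16$, regardless of the number of pieces (Lemma~\ref{lem:decomp}). Next, Grothendieck's theorem turns each piece into an electrical network, in such a way that both the flow and all potentials $My$ have small energy. Finally, we pass to a spectral sparsifier and round its electrical flow up to integers. The rounding error is governed by the sum of the resistances of the sparsifier's edges. We bound this sum by the length of a minimum spanning tree in the effective resistance metric (Lemma~\ref{lem:resistance}), and this tree is short because the piece has no small cuts.

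\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $A,B$ be real symmetric matrices, let $Q\in\DS(V,W)$, and put $\xi\ceq4\Cost(Q)$. Define $M\colon\R^{V\times W}\to\R^{V\cup W}$ by
\[
  (MF')_v\ceq\sum_{v',w'}A_{vv'}Q_{v'w'}F'(v',w'),\qquad
  (MF')_w\ceq\sum_{v',w'}B_{ww'}Q_{v'w'}F'(v',w').
\]
If $\norm{F'}_\infty\le1$, then $\norm{MF'}_Q=\max_{\norm F_\infty\le1}D_Q(F,F')\le\xi$ by \eqref{eq:four}. Let $P$ be given by Theorem~\ref{thm:rounding}. For $F'(v',w')=y_{v'}$ we have $MF'=(Ay,BQ^\top y)$, and for $F'(v',w')=z_{w'}$ we have $MF'=(AQz,Bz)$. Hence, in the operator norm from $\ell_\infty$ to $\ell_1$,
\[
  \norm{A-PBQ^\top}_{\infty\to1}\le C_0\xi
  \qquad\text{and}\qquad
  \norm{AQ-PB}_{\infty\to1}\le C_0\xi .
\]
Moreover, \eqref{eq:four} with $F(v,w)=y_v$ and $F'(v',w')=z_{w'}$ gives $\norm{AQ-QB}_{\infty\to1}\le\xi$. Since $A$ and $B$ are symmetric,
\[
  A-PBP^\top=(A-PBQ^\top)-P(AQ-QB)^\top+P(AQ-PB)^\top .
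\]
The norm $\norm{\cdot}_{\infty\to1}$ dominates the cut norm and is unchanged by transposition and by permuting rows. Therefore
\[
  \norm{A-PBP^\top}_\square\le(2C_0+1)\xi\le6\cdot10^6\cdot\Cost(Q).\qedhere
\]
\end{proof}

\section{Conclusion}

The bijective and the fractional cut distance agree up to an absolute constant, and the best such constant lies between $2.088$ and $6\cdot10^6$. Its value remains open. It would also be interesting to know whether Lemma~\ref{lem:decomp}, which controls all cuts simultaneously, can be combined with the methods of \cite{AO,OAI} to produce $O(1)$-thin matchings in the sense of \cite{HO}.

\appendix

\section{Proof of the Lower Bound}\label{app:lower}

Both constructions use the same building block. A \emph{ladder of length $\ell$} is a set of vertices arranged in \emph{levels} $0,1,\dots,2\ell$. Levels $0$ and $2\ell$ have one vertex each, and all other levels have two. The even levels belong to $V$ and the odd levels to $W$. For $0\le k<2\ell$, \emph{gap $k$} consists of the pairs $(v,w)$ with one vertex on level $k$ and the other on level $k+1$. Every vertex has a \emph{sign}: level $0$ is positive, level $2\ell$ is negative, and every other level has one vertex of each sign.

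We use two doubly stochastic matrices on a ladder.
\begin{itemize}
\item The \emph{mixed} alignment spreads mass $1$ uniformly over each gap.
\item The \emph{parallel} alignment gives mass $\frac12$ to both pairs of the first and of the last gap, and to the two pairs with equal signs in every other gap.
\end{itemize}
In either case, the ladder is a single component.

\subsection{Proof of Proposition~\ref{prop:system}}

Let $m\ge2$, and let $Q_0$ be the mixed alignment on $m$ disjoint ladders of length $m$. Put $a\ceq4/\pi$ and $\eta\ceq\sqrt{a/m}$. The random set $S$ has type~1 with probability $a/(1+a)$ and type~2 otherwise. Given the type, its intersections with the ladders are chosen independently, as follows.
\begin{description}
\item[Type 1.] Draw a pair $(v,w)$ of the ladder with probability $Q_0(v,w)/(2m)$. Take either $\{v,w\}$ or its complement in the ladder, with equal probability.
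\item[Type 2.] With probability $1-\eta$, take the empty set. Otherwise, take the union $T_k$ of the levels $0,\dots,k$, where $k$ is uniform in $\{0,\dots,2m-1\}$.
\end{description}

\begin{lemma}\label{lem:phi}
$\Phi\le\frac{a}{1+a}\cdot\frac m4+O(\sqrt m)$.
\end{lemma}
\begin{proof}
Let $F$ be $\{0,1\}$-valued. We first restrict it to the $i$-th ladder and work in the $L^2$-space of the probability measure $Q_0/(2m)$ on the pairs $(v,w)$ of this ladder. Let $\Pi_V$ and $\Pi_W$ be the conditional expectations given $v$ and given $w$, and let $\Pi\ceq\Pi_V-\Pi_W$. Then
\[
  F[\{v,w\}]=(\Pi F)(v,w).
\]
As a difference of orthogonal projections, $\Pi$ has norm at most $1$. It annihilates constants.

Let $\chi$ be the function equal to $(-1)^k$ on gap $k$. It has mean $0$ and norm $1$. Every vertex outside levels $0$ and $2m$ has half of its mass in each of two consecutive gaps. Hence $\Pi\chi$ equals $\chi$ on the first and the last gap and vanishes elsewhere, so $\norm{\Pi\chi}=m^{-1/2}$. Put $x_i\ceq\langle F,\chi\rangle$. Then $|x_i|\le\frac12$ and $\norm{F-\frac12-x_i\chi}^2=\frac14-x_i^2$, and therefore
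\[
  \norm{\Pi F}^2\le\Bigl(\sqrt{\tfrac14-x_i^2}+\tfrac12m^{-1/2}\Bigr)^2\le\tfrac14-x_i^2+m^{-1/2}.
\]

For type~1, the contributions of the ladders to $F[S]$ are independent and symmetric. Thus
\[
  \E\bigl(F[S]^2\mid\text{type 1}\bigr)\le\frac m4-\sum_ix_i^2+\sqrt m .
\]
For type~2, note that $F[T_k]$ is $(-1)^k$ times the mean of $F$ on gap $k$. So the $i$-th ladder contributes a random variable with mean $\eta x_i$ and variance at most $\eta$. By Cauchy--Schwarz,
\[
  \E\bigl(F[S]^2\mid\text{type 2}\bigr)\le\eta^2\Bigl(\sum_ix_i\Bigr)^2+\eta m\le a\sum_ix_i^2+\sqrt{am}.
\]
When we average over the two types, the terms $\sum_ix_i^2$ cancel.
\end{proof}

\begin{lemma}\label{lem:I}
$I\ge(1-o(1))\sqrt{m/\pi}$ as $m\to\infty$.
\end{lemma}
\begin{proof}
Let $\sigma$ be compliant. For each ladder, form the multigraph on its levels that has an edge between the levels of $v$ and $\sigma(v)$ for every $v\in V_0$ in the ladder. It is bipartite, levels $0$ and $2m$ have degree one, and all other levels have degree two. Hence it consists of even cycles and a path of even length from level $0$ to level $2m$. Select every second edge of each cycle and of the path, starting the path with the edge at level $0$. Let $X$ consist of the vertices $v$ whose edges were selected. In every ladder, $X\cup\sigma(X)$ then contains exactly one vertex of each of the levels $0,\dots,2m-1$.

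It follows that $X_\sigma[T_k]$ is $1$ for even $k$ and $0$ for odd $k$. So for type~2, the expectation of $|X_\sigma[S]|$ is $\eta m/2=\sqrt{m/\pi}$.

For type~1, the vertex $w$ is uniform on its level once the gap and $v$ are given. Hence $X_\sigma[\{v,w\}]=\one_X(v)-\one_{\sigma(X)}(w)$ is nonzero with probability $\frac12$. Whatever $\sigma$ is, $X_\sigma[S]$ is therefore a sum of $m$ independent variables with values $-1,0,1$ and probabilities $\frac14,\frac12,\frac14$. By the central limit theorem and the boundedness of the normalised second moments, its expected absolute value is $(1+o(1))\sqrt{2/\pi}\sqrt{m/2}=(1+o(1))\sqrt{m/\pi}$.
\end{proof}

Since $m/\pi=am/4$, the two lemmas give $I\to\infty$ and $I^2>J\Phi$ for all large $m$. For fixed $m$, both $I$ and $\Phi$ are continuous in the distribution of $S$, so a small perturbation makes all probabilities rational. This proves Proposition~\ref{prop:system}.

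\subsection{Proof of Proposition~\ref{prop:graphs}}

Adding a \emph{marker for} a set $Z\subseteq V\cup W$ means adding a new vertex to $G$ with neighbourhood $Z\cap V$ and a new vertex to $H$ with neighbourhood $Z\cap W$. The alignment $Q$ is extended by giving mass $1$ to the new pair. As in \cite{BGG}, markers let us discard unwanted bijections.

\begin{lemma}[Locking Components]\label{lem:lock}
Let $G,H$ have order $n$, and let $Q\in\DS(V,W)$ and $c\ge0$. If $\Cost(\sigma)>c\cdot\Cost(Q)$ for every compliant $\sigma$, then there are graphs $G',H'$ of the same order with $\nd(G',H')>c\cdot\ndOT(G',H')$.
\end{lemma}
\begin{proof}
Let $\theta\ceq n^2+n$, and add $i\theta$ markers for the $i$-th component of $Q$. The new pairs have discrepancy zero with all pairs in the support, so the cost of $Q$ does not change. The new vertices have degree at most $n$, and the vertices of the $i$-th component have degree between $i\theta$ and $i\theta+n$. A bijection that moves an old vertex out of its component thus changes a degree by at least $n^2$. Its cost is then at least $n^2$, which is an upper bound on all costs for $G,H$. Every other bijection restricts to a compliant bijection between $G$ and $H$, and costs at least as much as this restriction.
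\end{proof}

Write the distribution of $S$ as the uniform distribution on a list $S_1,\dots,S_r$. We call $V_0\cup W_0$ the \emph{core}. For each $g\in\{1,\dots,r\}$, add a \emph{group} of $N$ new ladders of length $\ell$. From now on, the word ladder refers to these only. We let $\ell\to\infty$, and implicit constants may depend on the test system and on $N$.

For $t\in\{2,4,\dots,2\ell-2\}$, the two \emph{halves at $t$} of a ladder are the union of its levels $0,\dots,t$ and the union of its levels $t,\dots,2\ell$. We write $\overline Z$ for the complement of a half $Z$ in its ladder. The graphs $G,H$ are defined as follows.
\begin{enumerate}
\item In each graph, a positive vertex of group $g$ is adjacent to the core vertices of that graph in $S_g$, and a negative vertex of group $g$ is adjacent to those outside $S_g$.
\item For every $g$ and $t$, and every ordered pair $(Z,Z')$ of halves at $t$ of two distinct ladders of group $g$, add a \emph{comparison marker} for $Z\cup\overline{Z'}$.
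\item For every ladder, add $\lceil\sqrt\ell\,\rceil$ \emph{sign markers} for the set of its positive vertices.
\end{enumerate}
There are no other edges, so every edge has exactly one end in a ladder. Let $Q$ consist of $Q_0$, the parallel alignments of the ladders, and the marker pairs.

\begin{lemma}\label{lem:frac}
$\Cost(Q)\le2r\ell\,(N^2+\Phi/4)+O(\sqrt\ell)$.
\end{lemma}
\begin{proof}
Two pairs in $\supp(Q)$ have discrepancy zero unless exactly one of them lies in a ladder. Since $D_Q$ is symmetric, it suffices to show that
\begin{equation}\label{eq:half}
  |D_Q(F,F')|\le r\ell\,(N^2+\Phi/4)+O(\sqrt\ell)
\end{equation}
for all $\{0,1\}$-valued $F,F'$ such that $F$ is supported on core and marker pairs and $F'$ on ladder pairs.

There are $O(1)$ pairs in first and last gaps. They have discrepancy zero with all comparison markers, so they contribute $O(\sqrt\ell)$. Every other ladder pair in $\supp(Q)$ has a common sign $s\in\{\pm1\}$. Its discrepancy with all sign markers is zero. If it lies in group $g$, its discrepancy with a core pair $(v,w)$ is $s\cdot(\one_{S_g}(v)-\one_{S_g}(w))$.

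Fix $g$ and $t$, and consider gaps $t-1$ and $t$ in the ladders of group $g$. Each of the $2N$ halves $Z$ at $t$ is separated from $\overline Z$ by one of these gaps. Let $p_Z,q_Z\in\{0,1\}$ be the values of $F'$ on the positive and the negative pair of that gap. Both pairs have their $V$-end in $Z$, so $F'[Z]=(p_Z+q_Z)/2$. Let
\[
  p\ceq\sum_Zp_Z,\qquad q\ceq\sum_Zq_Z,\qquad z\ceq\frac{p-q}2 .
\]
Against the core, these gaps contribute $z\cdot F[S_g]$. The only markers with which they have nonzero discrepancy are the comparison markers for $g$ and $t$. The marker for $(Z,Z')$ contributes either $0$ or $F'[Z]-F'[Z']$. These differences are antisymmetric, so the total contribution of the markers has absolute value at most
\[
  \sum_{Z,Z'}\bigl(F'[Z]-F'[Z']\bigr)_+
  \le\frac{p(2N-p)+q(2N-q)}2
  =N^2-\frac{(p-N)^2+(q-N)^2}2
  \le N^2-z^2 .
\]
Finally, $|z\cdot F[S_g]|+N^2-z^2\le N^2+F[S_g]^2/4$. Summing over all $g$ and the $\ell-1$ values of $t$ proves \eqref{eq:half}.
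\end{proof}

\begin{lemma}\label{lem:int}
Every compliant bijection $\sigma$ satisfies $\Cost(\sigma)\ge2r\ell\,\bigl(NI+N(N-1)\bigr)-O(\sqrt\ell)$.
\end{lemma}
\begin{proof}
For $X,Y\subseteq V$, let $\Delta(X,Y)\ceq\sum_{v\in X,\,v'\in Y}(A_{vv'}-B_{\sigma(v)\sigma(v')})$. Suppose that $\sigma$ changes the sign of exactly $k$ ladder vertices. At least $k/2$ of them have the same sign, and testing these against all sign markers gives $\Cost(\sigma)\ge k\sqrt\ell/2$. So we may assume that $k\le4r(NI+N^2)\sqrt\ell$.

Choose $X\subseteq V_0$ with $\sum_g|X_\sigma[S_g]|\ge rI$. Let $Y$ contain, from each of the levels $2,4,\dots,2\ell-2$ of each ladder of group $g$, the positive vertex if $X_\sigma[S_g]\ge0$ and the negative vertex otherwise. If $\sigma$ preserves the sign of such a vertex $v'$, then $\Delta(X,\{v'\})=|X_\sigma[S_g]|$. Hence
\[
  \Delta(X,Y)\ge r(\ell-1)NI-2k|V_0| .
\]

Let $Z_1,Z_2$ be the halves at $t$ of one ladder. They cover the ladder and intersect in level $t$, which contains one vertex of $Y$. Therefore $Y_\sigma[Z_1]+Y_\sigma[Z_2]=1$. Both summands are integers, so one is at least $1$ and the other is at most $0$. Consequently, for all $g$ and $t$ and each of the $N(N-1)$ ordered pairs of distinct ladders of group $g$, we can choose a comparison marker $v$ with
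\[
  \Delta(\{v\},Y)=Y_\sigma[Z]-Y_\sigma[Z']\ge1 .
\]
Let $X'$ consist of $X$ and the chosen markers. Then $\Delta(X',Y)\ge r\ell\,(NI+N(N-1))-O(\sqrt\ell)$. As $\Delta(X',X')=\Delta(Y,Y)=0$, we conclude that $\Cost(\sigma)\ge\Delta(X'\cup Y,X'\cup Y)=2\Delta(X',Y)$.
\end{proof}

We may assume that $c\ge0$. For large $\ell$, Lemmas~\ref{lem:frac} and~\ref{lem:int} show that the hypothesis of Lemma~\ref{lem:lock} holds. This proves Proposition~\ref{prop:graphs}.

\section{Proof of the Upper Bound}\label{app:upper}

\subparagraph*{Weightings and Flows.}
A \emph{weighting} $u$ of a finite set $U$ assigns a number $u_e\ge0$ to each unordered pair $e=vv'$ of distinct elements. Its restriction to the pairs inside $K\subseteq U$ is $u|_K$. For disjoint $S,T$, we write $u(S,T)$ for the total weight between $S$ and $T$. For $x\in\R^U$, let
\[
  \norm x_u\ceq\sum_{vv'}u_{vv'}|x_v-x_{v'}| .
\]
A \emph{flow} is an antisymmetric function $f$ on $U\times U$, and its \emph{divergence} is $\dv f(v)\ceq\sum_{v'}f(v,v')$. For $d\in\R^U$, we write $d(S)\ceq\sum_{v\in S}d(v)$. We say that $u$ \emph{carries} $d$ if $|d(S)|\le u(S,U\setminus S)$ for all $S\subseteq U$; in particular, $d(U)=0$. By the max-flow min-cut theorem, this holds if and only if there is a flow $f$ with $\dv f=d$ and $|f|\le u$. If $u$ and $d$ are integral, then $f$ can be chosen integral. We call $u$ \emph{well connected} if $u(S,U\setminus S)\ge1$ whenever $\emptyset\ne S\subsetneq U$.

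\subparagraph*{Electrical Networks.}
Let $c$ be a weighting with connected support. Its \emph{Laplacian} $L_c$ is the symmetric matrix with $x^\top L_cx=\sum_{vv'}c_{vv'}(x_v-x_{v'})^2$, and $L_c^+$ is its pseudoinverse. The \emph{effective resistance} of a pair is $R_c(vv')\ceq(\one_v-\one_{v'})^\top L_c^+(\one_v-\one_{v'})$. We use two classical facts (see \cite[Chapter~2]{LP}).
\begin{itemize}
\item \emph{Thomson's principle.} If $d(U)=0$, then $d^\top L_c^+d$ is the minimum of $\sum_ef_e^2/c_e$ over the flows on $\supp(c)$ with divergence $d$.
\item \emph{Star-mesh transformation.} Delete a vertex $v$, and add $c_{vz}c_{vz'}/\sum_{z''}c_{vz''}$ to the weight of each remaining pair $zz'$. This preserves connectivity and all effective resistances between the remaining vertices.
\end{itemize}

\subparagraph*{Tools from Analysis.}
We need two published theorems. The first is Grothendieck's theorem in factorisation form, with Krivine's bound on the constant.

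\begin{theorem}[{see \cite[Sections~2 and~4]{Pis}}]\label{thm:groth}
For every real matrix $T$, there is a probability vector $p$ on its rows such that, for all vectors $z,y$,
\[
  |z^\top Ty|\le1.79\,\norm T_{\infty\to1}\Bigl(\sum_ip_iz_i^2\Bigr)^{1/2}\norm y_\infty .
\]
\end{theorem}

\noindent Mixing $p$ with a small multiple of the uniform distribution, we may assume that all $p_i$ are positive, at the price of replacing $1.79$ by $2$. Taking $z_i=(Ty)_i/p_i$ then gives
\begin{equation}\label{eq:groth}
  \sum_i\frac{(Ty)_i^2}{p_i}\le4\norm T_{\infty\to1}^2\qquad\text{whenever }\norm y_\infty\le1 .
\end{equation}

\begin{theorem}[{\cite[Corollary~1.5]{MSS}}]\label{thm:mss}
Let $z_1,\dots,z_m$ be vectors in a Euclidean space such that $\sum_iz_iz_i^\top$ is the identity and $\norm{z_i}^2\le\delta$ for all $i$. Then the indices can be partitioned into two sets, for each of which the sum of the matrices $z_iz_i^\top$ has spectral norm at most $(1/\sqrt2+\sqrt\delta)^2$.
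\end{theorem}

\subsection{Decomposition into Well-Connected Pieces}

We repeatedly remove a set with small boundary and replace the flow passing through it by direct edges. The new edges may be used again in later steps, so the losses could accumulate. To prevent this, we choose the pieces so that the passing flow uses at most three quarters of each edge inside a piece. The last quarter pays for the piece.

\begin{lemma}[Decomposition]\label{lem:decomp}
Let $u$ be a weighting of $U$ that carries an integral vector $d$. Then there are a partition $\mathcal K$ of $U$ and, for each $K\in\mathcal K$, a well-connected weighting $\omega_K$ of $K$ that carries $d|_K$, such that
\[
  \sum_{K\in\mathcal K}\norm x_{\omega_K}\le16\norm x_u\qquad\text{for all }x\in\R^U .
\]
\end{lemma}
\begin{proof}
We use induction on $|U|$, the case $U=\emptyset$ being trivial. Write $\partial(S)\ceq u(S,U\setminus S)$. Since $d$ is integral, $\partial(S)<1$ implies $d(S)=0$. Let $C$ be an inclusion-minimal nonempty set with $\partial(C)<\frac34$; it exists because $\partial(U)=0$. For $S\subseteq C$, let $\ext(S)\ceq u(S,U\setminus C)$.

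\emph{Step 1: Routing through $C$.}
Fix a flow $f$ with $\dv f=d$ and $|f|\le u$. For $v\in C$, let $b(v)\ceq\sum_{v'\notin C}f(v',v)$. Then $b(C)=-d(C)=0$ and $|b(S)|\le\ext(S)$ for $S\subseteq C$. Consider a partition of $C$ into nonempty sets $S,S'$ with $\ext(S)\le\ext(S')$. Then $\ext(S)<\frac38$, and by the minimality of $C$,
\[
  u(S,S')=\partial(S)-\ext(S)\ge\tfrac34-\ext(S)\ge\ext(S)\ge|b(S)|=|b(S')| .
\]
So $u|_C$ carries $b$. Among the flows $g$ on $C$ with $\dv g=b$ and $|g|\le u$, choose one that minimises $\sum_e(|g_e|-\frac34u_e)_+$.

Form a digraph on $C$ with an arc $v\to v'$ whenever $g(v,v')<\frac34u_{vv'}$. Let $K_1,\dots,K_s$ be its strongly connected components, ordered so that no arc leads from an earlier component to a later one. Then
\begin{align}
  g(v,v')&\ge\tfrac34u_{vv'}&&\text{for }v\in K_i,\ v'\in K_j,\ i<j,\label{eq:between}\\
  |g(v,v')|&\le\tfrac34u_{vv'}&&\text{for distinct }v,v'\in K_i.\label{eq:inside}
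\end{align}
The first inequality holds by the choice of the order. For the second, suppose that $g(v,v')>\frac34u_{vv'}$. There is a directed path from $v$ to $v'$, and it does not use the pair $vv'$. Divert a small amount of flow from $vv'$ to this path. On the arcs of the path, the flow increases but stays below $\frac34u$. Hence it remains feasible and the corresponding terms of the objective do not increase. The term of $vv'$ decreases, a contradiction.

\emph{Step 2: The sets $K_i$ are valid pieces.}
Let $E$ and $E'$ be the unions of the components before and after $K_i$. By \eqref{eq:between},
\[
  \tfrac34u(E,C\setminus E)\le b(E)\le\ext(E)
  \qquad\text{and}\qquad
  \tfrac34u(C\setminus E',E')\le-b(E')\le\ext(E').
\]
Therefore
\[
  \partial(K_i)\le\ext(K_i)+\tfrac43\ext(E)+\tfrac43\ext(E')\le\tfrac43\partial(C)<1,
\]
and so $d(K_i)=0$. Now partition $K_i$ into nonempty sets $S,S'$. Both are proper subsets of $C$, and $|d(S)|=|d(S')|$ is an integer. Hence
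\[
  u(S,S')=\frac{\partial(S)+\partial(S')-\partial(K_i)}2
  \ge\max\bigl\{\tfrac34,|d(S)|\bigr\}-\tfrac12
  \ge\tfrac14\max\{1,|d(S)|\}.
\]
Thus $\omega_{K_i}\ceq4u|_{K_i}$ is well connected and carries $d|_{K_i}$.

\emph{Step 3: Removing $C$.}
Let $h$ be the flow that equals $g$ inside $C$, equals $f$ between $C$ and $U\setminus C$, and vanishes inside $U\setminus C$. Its divergence is zero on $C$. Decompose $h$ into weighted cycles and paths that follow the direction of $h$, where each path leads from a vertex of positive divergence to one of negative divergence. All paths have both ends outside $C$. Obtain $u'$ from $u|_{U\setminus C}$ by adding the weight of each path to the pair formed by its ends.

The weighting $u'$ carries $d|_{U\setminus C}$: keep $f$ inside $U\setminus C$, and send the flow of each path directly between its ends. By the triangle inequality along the paths, $|h|\le u$ and \eqref{eq:inside},
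\[
  \norm x_{u'}\le\norm x_{u|_{U\setminus C}}+\norm x_{|h|}
  \le\norm x_u-\frac14\sum_i\norm x_{u|_{K_i}}
  =\norm x_u-\frac1{16}\sum_i\norm x_{\omega_{K_i}} .
\]
Apply the induction hypothesis to $u'$ and add the pieces $K_1,\dots,K_s$.
\end{proof}

\subsection{Rounding a Well-Connected Piece}

For a weighting $c$ of $U$ with connected support, let
\[
  \Psi(c)\ceq\sum_ec_eR_c(e)^2
  \qquad\text{and}\qquad
  \tau(c)\ceq\min_T\sum_{e\in T}R_c(e),
\]
where $T$ ranges over the spanning trees of the complete graph on $U$.

\begin{lemma}\label{lem:resistance}
$\Psi(c)\le2\tau(c)$.
\end{lemma}
\begin{proof}
We use induction on $|U|$; both sides vanish for $|U|=1$. Let $v$ be a leaf of an optimal tree, let $v^*$ be its neighbour in the tree, and obtain $c'$ by the star-mesh transformation at $v$. Then $\tau(c')\le\tau(c)-R_c(vv^*)$. So it suffices to show that $\Psi(c)-\Psi(c')\le2R_c(vv^*)$.

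Let $a\ceq\sum_zc_{vz}$, and let $p$ be the probability vector with $p_v=0$ and $p_z=c_{vz}/a$ for $z\ne v$. For $z,z'\ne v$, put
\[
  \gamma(z,z')\ceq(\one_z-p)^\top L_c^+(\one_{z'}-p)
  \qquad\text{and}\qquad
  s(z)\ceq\gamma(z,z)\ge0 .
\]
Since $\one_v-p=L_c\one_v/a$, we have $(\one_v-p)^\top L_c^+x=x_v/a$ for every $x$ with coordinate sum zero. Consequently, for all $z,z'\ne v$,
\[
  R_c(vz)=\frac1a+s(z)
  \qquad\text{and}\qquad
  R_c(zz')=s(z)+s(z')-2\gamma(z,z').
\]
Now draw $z,z'$ independently from $p$, and let $\mu\ceq\E\,s(z)$. The conditional expectation of $\gamma(z,z')$ given either variable is zero. Hence
\[
  \E\bigl(R_c(zz')^2\bigr)\ge\E\bigl((s(z)+s(z'))^2\bigr)=2\,\E\bigl(s(z)^2\bigr)+2\mu^2 .
\]
The transformation removes the weights $ap_z$ at $v$ and adds $ap_zp_{z'}$ to each unordered pair $zz'$. Therefore
\[
  \Psi(c)-\Psi(c')=a\,\E\bigl(R_c(vz)^2\bigr)-\frac a2\,\E\bigl(R_c(zz')^2\bigr)
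  \le\frac1a+2\mu-a\mu^2\le\frac2a\le2R_c(vv^*).\qedhere
\]
\end{proof}

The next lemma is the standard halving argument (compare \cite{HarO,FY,PZ}). We include the proof because we need a lower bound on every surviving weight. The symbol $\preceq$ denotes the positive semidefinite order.

\begin{lemma}\label{lem:sparsifier}
For every weighting $c$ with connected support on at least two vertices, there is a weighting $h$ with $\frac12L_c\preceq L_h\preceq2L_c$ and $h_eR_c(e)\ge1/1200$ for all $e\in\supp(h)$.
\end{lemma}
\begin{proof}
We work with parallel edges, and we call the weight of an edge $e$ times $R_c(e)$ its \emph{score}. Let $\eps\ceq1/600$ and $\delta_j\ceq2^{j-s}\eps$, where the integer $s\ge0$ is so large that all edges of $\supp(c)$ have score at least $\delta_0$. Split each of them into equal parallel copies with scores in $(\delta_0/2,\delta_0]$. The resulting multigraph has Laplacian $L_0=L_c$.

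Suppose that for some $j<s$ we have a multigraph with scores in $(\delta_j/2,\delta_j]$ and Laplacian $L_j\succeq\frac12L_c$. To an edge $vv'$ of weight $\lambda$, assign the vector $\sqrt\lambda\,(L_j^+)^{1/2}(\one_v-\one_{v'})$. On the orthogonal complement of the constants, these vectors satisfy the hypothesis of Theorem~\ref{thm:mss} with $\delta=2\delta_j$. So the edges split into two classes, each with Laplacian at most
\[
  \tfrac12\bigl(1+2\sqrt{\delta_j}\bigr)^2L_j\preceq\tfrac12\bigl(1+5\sqrt{\delta_j}\bigr)L_j .
\]
Keep one class and double its weights. The new scores lie in $(\delta_{j+1}/2,\delta_{j+1}]$. Since the Laplacians of the two classes sum to $L_j$, the new Laplacian satisfies
\[
  \bigl(1-5\sqrt{\delta_j}\bigr)L_j\preceq L_{j+1}\preceq\bigl(1+5\sqrt{\delta_j}\bigr)L_j .
\]
We have $\sum_{j<s}5\sqrt{\delta_j}\le5\sqrt\eps/(\sqrt2-1)<\frac12$. Thus $\frac12L_c\preceq L_j\preceq e^{1/2}L_c$ at all stages, and the process continues up to $j=s$. At that point all scores exceed $\eps/2$, and merging parallel edges gives $h$.
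\end{proof}

\begin{lemma}\label{lem:piece}
Let $\omega$ be a well-connected weighting on at least two vertices that carries $d$. Let $c$ be a weighting with the same support, and put $\mathcal E\ceq\sum_{e\in\supp(\omega)}\omega_e^2/c_e$. Then there is an integral weighting $k$ that carries $d$ and satisfies
\[
  \norm x_k\le2\cdot10^4\sqrt{\mathcal E\cdot x^\top L_cx}\qquad\text{for all }x .
\]
\end{lemma}
\begin{proof}
For $t>0$, let $\kappa(t)$ be the number of components of the graph formed by all pairs $e$ with $R_c(e)\le t$. By Kruskal's algorithm, $\tau(c)=\int_0^\infty(\kappa(t)-1)\,dt$. If $\kappa(t)\ge2$, then the pairs with $R_c(e)>t$ have total $\omega$-weight at least $\kappa(t)/2$, because $\omega$ is well connected. Integrating over $t$, and using Cauchy--Schwarz and Lemma~\ref{lem:resistance}, we obtain
\[
  \tau(c)\le2\sum_e\omega_eR_c(e)\le2\sqrt{\mathcal E\,\Psi(c)}\le2\sqrt{2\mathcal E\,\tau(c)} .
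\]
Hence $\tau(c)\le8\mathcal E$.

Let $h$ be given by Lemma~\ref{lem:sparsifier}, so that $\frac12R_c\le R_h\le2R_c$. Applying Lemma~\ref{lem:resistance} again, this time to $h$, gives
\[
  \frac1{1200^2}\sum_{e\in\supp(h)}\frac1{h_e}
  \le\sum_eh_eR_c(e)^2\le4\Psi(h)\le8\tau(h)\le16\tau(c)\le128\,\mathcal E .
\]
Since $\omega$ carries $d$, Thomson's principle shows that $d^\top L_c^+d\le\mathcal E$. So there is a flow $f$ on $\supp(h)$ with divergence $d$ and $\sum_ef_e^2/h_e=d^\top L_h^+d\le2\mathcal E$. Let $k_e\ceq\lceil|f_e|\rceil$. Then $k$ carries $d$, vanishes outside $\supp(h)$, and satisfies $k_e\le|f_e|+1$. By Cauchy--Schwarz,
\[
  \norm x_k\le\Bigl(\sqrt{2\mathcal E}+1200\sqrt{128\,\mathcal E}\Bigr)\sqrt{x^\top L_hx}
  \le19202\sqrt{\mathcal E\cdot x^\top L_cx}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rounding}}

Let $\xi\ceq\max_{\norm y_\infty\le1}\norm{My}_Q$. As a weighting of $V\cup W$, the matrix $Q$ carries $d\ceq\one_V-\one_W$. Apply Lemma~\ref{lem:decomp}, and let $\omega\ceq\sum_K\omega_K$. Every piece has at least two vertices, because $d(K)=0$.

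Let $T$ be the matrix with one row for each $vv'\in\supp(\omega)$, oriented arbitrarily, such that $(Ty)_{vv'}=\omega_{vv'}\bigl((My)_v-(My)_{v'}\bigr)$. Then $\norm{Ty}_1=\norm{My}_\omega$, so $\norm T_{\infty\to1}\le16\xi$. Choose a positive probability vector $p$ as in \eqref{eq:groth}. Define $c_e\ceq\omega_e^2/p_e$ on $\supp(\omega)$ and $c_e\ceq0$ elsewhere. For a piece $K$, let $L_K$ be the Laplacian of $c|_K$, and let $\mathcal E_K\ceq\sum_{e\in\supp(\omega_K)}\omega_e^2/c_e$. For $x=My$ with $\norm y_\infty\le1$, we then have
\[
  \sum_K\mathcal E_K=\sum_ep_e=1
  \qquad\text{and}\qquad
  \sum_Kx^\top L_Kx=\sum_e\frac{(Ty)_e^2}{p_e}\le(32\xi)^2 .
\]
Apply Lemma~\ref{lem:piece} to each piece, and let $k$ be the sum of the resulting integral weightings. It carries $d$, and by Cauchy--Schwarz, every such $x$ satisfies
\[
  \norm x_k\le2\cdot10^4\sum_K\sqrt{\mathcal E_K\cdot x^\top L_Kx}\le2\cdot10^4\cdot32\,\xi=C_0\xi .
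\]

Finally, take an integral flow $f$ with $\dv f=d$ and $|f|\le k$. It decomposes into cycles and $n$ unit paths following its direction, where each vertex of $V$ is the start of exactly one path and each vertex of $W$ is the end of exactly one path. Let $P$ match the two ends of each path. The triangle inequality along the paths gives $\norm x_P\le\norm x_k$ for all $x$, and the theorem follows.\qed

\end{document}
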